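# Universality of planar Ising spin correlations on arbitrary space-like surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chelkak's s-embeddings draw a planar Ising model as a discrete surface in Minkowski space $\mathbb R^{2,1}$. We prove that if these surfaces converge uniformly to a uniformly space-like Lipschitz surface, then all spin correlations, normalised by one-point functions, converge to a limit depending only on that surface. No smoothness is assumed, and nothing is assumed about angles, degrees, coupling constants or the relative sizes of faces. For maximal surfaces the limit is given by conformal field theory. We also remove the non-degeneracy assumption Exp-Fat from the RSW theorem and from the regularity theory on s-embeddings.

## 1. Introduction

### 1.1 Setting

An *s-embedding* $\mathcal S$ [C] is a locally finite, edge-to-edge tiling of a planar region by simple quadrilaterals (*quads*), not necessarily convex. Its vertices are alternately black and white, and there is a real function $Q$ with
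$$Q(v)-Q(u)=|v-u|$$
on every edge with black end $v$ and white end $u$. Locally this says that each quad is tangential. To a quad $v_0u_0v_1u_1$ with half-angles $\phi$ we attach $\theta\in(0,\pi/2)$ and $x\in(0,1)$ by
$$\tan^2\theta=\frac{\sin\phi_{v_0}\sin\phi_{v_1}}{\sin\phi_{u_0}\sin\phi_{u_1}},\qquad x=\tan\frac\theta2 .$$
Spins $\sigma_u=\pm1$ sit on white vertices. The weight of a configuration is the product of $x$ over the quads whose two spins disagree. See [C, M1] for how general planar Ising models are drawn in this way.

Inside each quad we set $Q(z)=\min_{j}\,(Q(u_j)+|z-u_j|)$. This extension is linear on edges and 1-Lipschitz along segments.

Throughout, $\kappa<1$ and $\vartheta:\mathbb C\to\mathbb R$ is $\kappa$-Lipschitz. We use the following terms.

- $\mathcal S_n\to\vartheta$ *on an open set* $U$ if each compact subset of $U$ is eventually covered, the diameters of the quads meeting it tend to $0$, and $Q_n\to\vartheta$ uniformly on it.
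- $\mathcal S$ is *$\delta$-space-like* on a set if it covers the set by quads of diameter at most $\delta$, and $|Q(z)-Q(w)|\le\kappa|z-w|+\delta$ there. Up to constants this is the condition $\mathrm{Lip}(\kappa,\delta)$ of [CLR, C]. When $\delta\to0$, such embeddings converge along a subsequence to some $\vartheta$, after adding constants to $Q$.
- To *wire* a closed connected set is to put $x=\theta=0$ on all quads meeting it. For a Jordan domain $\Omega$, the expectation $\langle\cdot\rangle^+_{\Omega,\mathcal S}$ is obtained by wiring $\mathbb C\setminus\Omega$ and giving it spin $+1$.

### 1.2 Previous results

Convergence of spin correlations was proved on the critical square lattice by Chelkak, Hongler and Izyurov [CHI], and in the massive regime by Park [P1]. Chelkak, Izyurov and Mahfouf [CIM] extended both results to isoradial graphs with bounded angles. Mahfouf [M2] treated critical doubly periodic graphs.

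For s-embeddings with uniformly bounded geometry, Chelkak and Wei [CW] proved strong RSW estimates. They note that these, with [P2, CF], give convergence of normalised spin correlations in Park's setting of maximal surfaces.

For general $\vartheta$, Mahfouf [M3] proved convergence of full-plane fermion and energy correlations. He lists spin correlations in this setting as a major open problem.

That work, the RSW theorem of [M1] and the regularity theory of [CLR, C] all use an additional assumption, Exp-Fat, which restricts the presence of very thin quads. Whether it is needed for RSW is recorded as unknown in [CW, §1.2].

### 1.3 New results

**Theorem 1.** *Let $\mathcal S_n\to\vartheta$ on $U$. Let $\Omega,\Omega_1,\dots,\Omega_k\Subset U$ be Jordan domains, and let white vertices $u_j=u_j^n$ converge to distinct points $z_j\in\Omega\cap\Omega_j$. Then*
$$\lim_{n\to\infty}\frac{\langle\sigma_{u_1}\cdots\sigma_{u_k}\rangle^+_{\Omega,\mathcal S_n}}{\prod_{j}\langle\sigma_{u_j}\rangle^+_{\Omega_j,\mathcal S_n}}\tag{1}$$
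*exists in $(0,\infty)$ and depends only on $\vartheta$, the domains and the points $z_j$.*

*If $\mathcal S_n$ is $\delta_n$-space-like on $U=\mathbb C$ with $\delta_n\to0$, and $k$ is even, the same holds with the infinite-volume correlation in the numerator.*

Every $\vartheta$ occurs as a limit (Lemma 9). The normalisation is local, since $\Omega_j$ may be any small disc around $z_j$.

**Corollary 2.** *Suppose also that $U$ is simply connected and that the graph of $\vartheta$ over $U$ is a maximal surface (zero mean curvature in $\mathbb R^{2,1}$), with conformal coordinate $\zeta$. Then (1) equals the corresponding ratio of the conformally covariant correlations of [CHI], in the domains $\zeta(\Omega),\zeta(\Omega_j)$. In particular, if all $\Omega_j=\Omega$ and $w_j$ is the image of $\zeta(z_j)$ under a conformal map of $\zeta(\Omega)$ onto the upper half-plane, then (1) equals*
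$$\Bigl(2^{-k}\sum_{s\in\{\pm1\}^k}\ \prod_{i<j}\Bigl|\frac{w_i-w_j}{w_i-\overline{w_j}}\Bigr|^{s_is_j/2}\Bigr)^{1/2}.$$

The case $\vartheta=0$, $\zeta(z)=z$ covers all isoradial graphs and all of Lis's circle patterns [L] whose mesh tends to zero, with no angle condition.

**Theorem 3.** *There are $c,C>0$, depending only on $\kappa$, with the following property. Let $\mathcal S$ be $\delta$-space-like on $\{r<|z|<2r\}$, where $r\ge C\delta$. Under any boundary conditions, the FK-Ising model contains an open circuit around this annulus with probability at least $c$. The same holds for dual circuits.*

**Theorem 4.** *Let $\mathcal S$ be $\delta$-space-like on $B=B(z,r)$, where $r\ge C\delta$ and $C=C(\kappa)$. Let $F$ be s-holomorphic on $B$, with primitives $I_F$ and $H_F$ as in (4) below. Then*
$$|F(z)|\le Cr^{-1}\operatorname{osc}_B I_F,\tag{2}$$
$$|F(z)|^2\le Cr^{-1}\operatorname{osc}_B H_F,\tag{3}$$
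*where the oscillations are taken over vertices.*

In [CLR, §6] and [C, §2.6] these bounds come with an alternative of exponential blow-up, and Exp-Fat serves to exclude it. Theorem 4 shows that the bounds always hold.

We do not give a closed formula for (1) on a general surface, and we do not compute the one-point functions used as normalisation.

### 1.4 Method

The main new tool is Lemma 5, which follows a zero of $F-tG$ as $t$ increases and does not depend on the shapes of quads. It yields Theorem 4. With Theorem 4 we control cross-ratios of partition functions, written as determinants in the spirit of [Pal]. This lets us replace one embedding by another, piece by piece.

Proving universality by gluing lattices is an idea from [CIM], and surgery on s-embeddings appears in [M1]. Our gluing uses weighted Voronoi diagrams and is related to the Lorentzian description in [ADMPS]. Lemma 15 adapts Kesten's argument [K].

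We write $a_n\sim b_n$ for $a_n/b_n\to1$. We pass to subsequences without changing notation.

## 2. Background

We use the Griffiths and FKG inequalities and the standard properties of the FK representation. From [AIM] we use the factorisation of a quasiregular map into a holomorphic function and a quasiconformal homeomorphism of $\mathbb C$. We also use that such homeomorphisms are quasisymmetric and locally bi-Hölder. The Ising-specific inputs are the following.

**(B1) Fermions** [C, §2; CCK]. On a quad with edges $c_{ij}=v_iu_j$, the propagation equation is
$$X(c_{ij})=X(c_{i,1-j})\cos\theta+X(c_{1-i,j})\sin\theta .$$
Here $X$ is real and changes sign around every quad and every vertex. A solution *branches* at a vertex if the sign change there is omitted. The Kadanoff–Ceva correlator $\langle\chi_c\sigma_u\mu_v\rangle$ is a non-zero solution branching at the white vertex $u$ and the black vertex $v$.

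On an s-embedding put $\mathcal X(c)=\sqrt{v-u}$. The formula $X(c)=\sqrt2\operatorname{Re}(F\mathcal X(c))$ identifies solutions with *s-holomorphic functions*. These are the complex functions $F$, constant on each quad, for which the right side is the same on both sides of each edge. Around a branch point $F$ changes sign. Constants are s-holomorphic.

**(B2) The function $H$** [C, §2; CIM, §2.2]. A solution on any weighted quadrangulation defines a function $H_X$ on vertices and quad centres $o$ by
$$H_X(v_i)-H_X(u_j)=X(c_{ij})^2,\qquad H_X(v_i)-H_X(o)=X(c_{i0})X(c_{i1})\cos\theta .$$
We regard each centre as adjacent to the four vertices of its quad.

The function $H_X$ satisfies the maximum principle except at black branch points, and the minimum principle except at white branch points. A connected wired set counts here as one white vertex. By Park's comparison principle, a difference $H_X-H_Y$ has no strict local extremum away from branch points. Exchanging the colours reverses the signs of $Q$ and $H$.

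**(B3) Determinant formula** [D; BdT]. On a finite quadrangulation of the sphere, let $\mathsf K$ be the square matrix of the propagation equations for $c_{00}$ and $c_{11}$ in all quads. It is a Kasteleyn matrix of Dubédat's bipartite graph, and
$$|\det\mathsf K|=2^{\#\text{black}-2}\,Z^2\prod\cos^2(\theta/2),$$
where $Z$ is the partition function. By analyticity this also holds for negative $\theta$. Replacing $\theta$ by $-\theta$ along a path of white diagonals inserts the spins at its two ends into $Z$, and makes solutions branch there.

**(B4) RSW for bounded geometry** [M1]. Theorem 3 holds if all edge lengths are comparable to $\delta$ and all angles are bounded below, with constants depending on these bounds.

For s-holomorphic $F,G$ the forms
$$dI_F=F\,dz+\overline F\,dQ,\qquad dH[F,G]=\operatorname{Re}\bigl(FG\,dz+F\overline G\,dQ\bigr)\tag{4}$$
are closed. Indeed, they are exact on each quad, and their tangential parts agree across edges. On vertices, $H_F:=H[F,F]$ coincides with $H_X$. For a constant $a$ we have
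$$I_a=az+\bar aQ,\qquad H_a=\operatorname{Re}(a^2z)+|a|^2Q,\qquad H[a,F]=\operatorname{Re}(aI_F).$$

## 3. Moving zeros and compactness

Let $\mathcal D$ be a finite set of quads, possibly lifted to a double cover. Call a vertex *interior* if all its quads belong to $\mathcal D$ and it is not a branch point. Say that $F$ *vanishes on the edge* $c$ if $0$ lies on the segment joining the values of $F$ on the two sides of $c$. This implies $X(c)=0$.

**Lemma 5.** *Let $F,G$ be s-holomorphic on $\mathcal D$. Assume that $0$ is not in the convex hull of the values of $G$ around any interior vertex. Suppose $F-t_0G$ vanishes on an edge $c_0$. Then there are an edge path $c_1,\dots,c_m$ from an endpoint of $c_0$ to a non-interior vertex, and numbers $t_0\le t_1\le\dots\le t_m$, such that $F-t_kG$ vanishes on $c_k$.*

*Proof.* **Winding numbers.** Join the values of $F$ around an interior vertex $v$, in counterclockwise order, into a closed polygon. If $F$ vanishes on no edge at $v$, let $w_v(F)$ be the winding number of this polygon about $0$. We claim that $w_v(F)\ge0$.

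After adding a small constant we may assume $X\ne0$ on the edges at $v$. Go once around $v$, carrying a unit vector $\tau$. Inside a quad, keep $F$ fixed and rotate $\tau$ counterclockwise from one value of $\mathcal X/|\mathcal X|$ to the next. Across an edge, keep $\tau$ fixed and move $F$ along the side of the polygon.

The argument of $F\tau$ changes in total by $2\pi w_v+\pi$. In moves of the second kind $\operatorname{Re}(F\tau)$ is a non-zero constant. So $F\tau$ crosses the imaginary axis only counterclockwise, and $2\pi w_v+\pi\ge0$. This proves the claim.

**Starting the path.** Put $F_0=F-t_0G$, and consider the connected set of edges, containing $c_0$, on which $F_0$ vanishes. If it reaches a non-interior vertex we are done. Otherwise $F_0$ takes different values on the two sides of one of these edges, since if not, the value $0$ would spread from quad to quad up to the boundary.

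Let $v$ be an endpoint of that edge. The sides of the polygon at $v$ have pairwise different directions $i\overline{\mathcal X(c)}\,\mathbb R$. Hence $w_v(F_0-b)$ jumps by one when $b$ crosses a generic point of the side containing $0$. The open set $\{b:w_v(F_0-b)>0\}$ therefore accumulates at $0$.

**Moving.** Take a generic $b$ in this set and consider $F-tG-b$ for $t\ge t_0$. It vanishes on each edge for at most one $t$. It never vanishes simultaneously on two edges with a common vertex, because their values of $\mathcal X$ are linearly independent over $\mathbb R$. When it vanishes on an edge $vv'$ with interior endpoints, $w_v+w_{v'}$ does not change, because the two polygons traverse their common side in opposite directions.

Stay at $v$ until $w_v$ drops, then cross the responsible edge to $v'$. If $v'$ is interior, then $w_{v'}>0$ just afterwards, and we repeat. All winding numbers are zero for large $t$, uniformly in $|b|\le1$. So we reach a non-interior vertex. Only finitely many paths can arise, and we let $b\to0$. ∎

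Along $c_k$, the increments of $I_F$ and $H_F$ are $t_k$ and $t_k^2$ times those of $I_G$ and $H_G$. Suppose $t_0\ge1$. Since $t_k$ is monotone, Abel summation gives, for the starting vertex $v_0$ and any vertex $v$ of the path,
$$|I_G(v)-I_G(v_0)|\le\operatorname{osc}I_F,\qquad |H_G(v)-H_G(v_0)|\le\operatorname{osc}H_F.\tag{5}$$

**Proof of (2).** Take $G$ to be the constant $a=F(z)\neq0$, and $t_0=1$. The path travels a distance at least $r/2$, so (5) gives $|a|((1-\kappa)r/2-\delta)\le\operatorname{osc}I_F$. ∎

**Lemma 6.** *Both $|F|$ and $|I_F|$ satisfy the maximum principle away from branch points. For $|I_F|$ it also holds on a disc with one branch point, if $I_F$ is normalised to vanish there. In the setting of Theorem 4, $|F(z)|\le Cr^{-1}\|F\|_{L^2(B)}$.*

*Proof.* On one side of the last edge of the path just used, $|F|\ge t_m|a|\ge|a|$. This is the maximum principle for $|F|$.

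The Jacobian of the Lipschitz map $I_F$ is
$$J=|F|^2+2\operatorname{Re}(\overline F^{\,2}\partial Q)\ge0.\tag{6}$$
Since $\nabla Q$ is piecewise a radial unit field, $J>0$ almost everywhere on $\{F\neq0\}$. The map $I_F$ has degree zero over points of modulus larger than its boundary maximum. Hence $\int J=0$ over the open set where $|I_F|$ exceeds that maximum. So $I_F$ is locally constant on this set, which must then be empty. The same argument applies on a branched double cover of a disc.

Finally, choose a circle about $z$ of radius in $(r/2,r)$ on which $\int|F||dz|\le C\|F\|_{L^2(B)}$. This bounds $\operatorname{osc}I_F$ on the circle, hence inside it, and (2) applies. ∎

Call a continuous function $f$ a *$\vartheta$-solution* if $f\,dz+\bar f\,d\vartheta$ is closed. We define $I_f$ and $H[f,g]$ by (4) with $\vartheta$ in place of $Q$.

**Proposition 7.** *If $\mathcal S_n\to\vartheta$ and $I_{F_n}$ is locally bounded, then a subsequence of $F_n$ converges locally uniformly to a $\vartheta$-solution $f$, and the primitives converge too. For every $\vartheta$-solution, $f$ and $I_f$ are quasiregular, with distortion bounded in terms of $\kappa$.*

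*Proof.* By (2), the maps $I_{F_n}$ are locally uniformly Lipschitz. Let $I$ be a subsequential limit. By (6) and weak continuity of Jacobians, at almost every point $I-az-\bar a\vartheta$ has non-negative Jacobian for all $a\in\mathbb C$.

Put $\nu=\partial\vartheta$, so that $|\nu|\le\kappa/2$. At such a point choose $a=f(z)$ with $a+\bar a\nu=\partial I$. The Jacobian is then $-|\bar\partial I-\bar a\bar\nu|^2$, so it vanishes. Thus $dI=f\,dz+\bar f\,d\vartheta$ with $f\in L^\infty_{\rm loc}$. This means that
$$Df:=\bar\partial(f+\nu\bar f)-\partial(\bar\nu\bar f)=0 .$$

Let $\mathcal B$ be the Beurling transform and $Pf=\nu\bar f-\mathcal B(\bar\nu\bar f)$, so that $D=\bar\partial(1+P)$. The operator $P$ has norm at most $\kappa$ on $L^2(\mathbb C)$. It also has norm at most $\kappa$ on $W^{1,2}(\mathbb C)$, because there $\bar\partial Pf=\nu\bar\partial\bar f-\bar\nu\partial\bar f$.

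For a smooth cutoff $\chi$ we have $D(\chi f)\in L^2$. Hence $(1+P)(\chi f)\in W^{1,2}$, and so $\chi f\in W^{1,2}$. The equation now gives $|\bar\partial f|\le\kappa|\partial f|$. Thus $f$ is quasiregular, and in particular continuous. Also $|\bar\partial I|\le\kappa|\partial I|$. The same reasoning applies to any $\vartheta$-solution, and the product rule shows that $dH[f,g]$ is closed.

By continuity, $\operatorname{osc}_{B(z,r)}(I-I_{f(z)})=o(r)$ locally uniformly in $z$. Applying (2) to $F_n-f(z)$ gives $F_n\to f$ locally uniformly. The primitives converge because $dQ_n\to d\vartheta$ weak-$*$. ∎

In particular, a non-zero $\vartheta$-solution on a connected open set has isolated zeros of positive order.

**Lemma 8.** *If $f,g$ are non-zero $\vartheta$-solutions on a connected open set, then $H[f,g]$ has no local extremum.*

*Proof.* Where $fg\ne0$, the function $H[f,g]$ increases in the direction $\overline{fg}$ at rate at least $(1-\kappa)|fg|$. So a local extremum can only occur at a zero of $fg$, and it must be strict. It would then be an attracting or repelling equilibrium for a smooth vector field whose direction is close to that of $\overline{fg}$. Such an equilibrium has index $+1$, whereas the index of $\overline{fg}$ is negative. ∎

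## 4. Gluing s-embeddings

Let $\mathcal S_n\to\vartheta$ on $U$. Choose $\varepsilon=\varepsilon_n\to0$ so slowly that, on compact sets, the quad diameters and $|Q_n-\vartheta|$ are $o(\varepsilon)$.

**Lemma 9.** *For compact $K\subset U$ and large $n$ there are s-embeddings $\mathcal H_n[K]$ of the whole plane with the following properties.*

1. *Their quads have diameter $O(\varepsilon)$, and $Q=\vartheta+O(\varepsilon)$.*
2. *$\mathcal H_n[K]$ coincides with $\mathcal S_n$ at distance more than $C\varepsilon$ from $\mathbb C\setminus K$.*
3. *$\mathcal H_n[K]$ and $\mathcal H_n[K']$ coincide at distance more than $C\varepsilon$ from $K\triangle K'$.*
4. *The reference lattice $\mathcal R_n=\mathcal H_n[\emptyset]$ depends only on $\kappa$, $\vartheta$ and $\varepsilon$. Up to translation and scaling by $\varepsilon$, its quads come from a finite list depending only on $\kappa$.*

*Proof.* We choose sites with heights. Take the white vertices of $\mathcal S_n$ in $K$, with heights $Q_n$. Add the points of $\varepsilon\mathbb Z^2$ at distance at least $\varepsilon$ from all of these, with heights $\vartheta$ rounded down to a multiple of $(1-\kappa)\varepsilon/2$.

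Any two sites satisfy
$$|Q(u)-Q(u')|<|u-u'|.\tag{7}$$
For $|u-u'|\ge\varepsilon$ this follows from the Lipschitz bound on $\vartheta$. For the two white vertices of one quad it follows from the triangle inequality. Hence each white vertex is a strict local minimum of $Q_n$. A segment on which $Q_n$ increases with slope one therefore cannot end at a white vertex, which proves (7) in the remaining cases.

Put $Q(z)=\min_u(Q(u)+|z-u|)$, and call the minimisers the *nearest* sites of $z$. Every point is within $O(\varepsilon)$ of a site. So $Q=\vartheta+O(\varepsilon)$, and nearest sites are within $O(\varepsilon)$. By (7), the cell of points to which $u$ is nearest is a bounded star-shaped neighbourhood of $u$, bounded by arcs of hyperbolas or lines.

As black vertices take the points with at least three nearest sites, together with the black vertices of $\mathcal S_n$ in $K$ that have two. Join each black vertex to its nearest sites. Each boundary arc between consecutive black vertices then lies in one simple quad, formed by the segments joining the arc to its two sites. These quads tile the plane, and $Q(v)-Q(u)=|v-u|$ on their edges. This proves 1.

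The construction has range $O(\varepsilon)$, which proves 3. For $K=\emptyset$ there are finitely many local patterns of height differences, which proves 4.

For 2, note that deep inside $K$ we have $Q=Q_n$, since $Q_n$ is 1-Lipschitz and is a minimum of two cones on each quad. Let $u$ be a nearest site of $z\ne u$. Then $Q_n$ increases with slope one along $[u,z]$. Near $z$ this segment must follow a ray from a white vertex $u'$ of a quad containing $z$. If $u'\ne u$, a segment of slope one would end at $u$ or at $u'$, which is impossible. So $u=u'$, and the construction returns the vertices and edges of $\mathcal S_n$. ∎

## 5. Estimates in terms of $H$

We first construct a solution whose function $H$ has closed level lines.

**Lemma 10.** *There is $L=L(\kappa)$ with the following property. Let $\mathcal S_n\to\vartheta$ near $\overline B(p,R)$. Along a subsequence there are s-holomorphic $G_n$ on $B(p,R)$, branching at white vertices $p_n\to p$, that converge on the punctured disc to a nowhere vanishing $g$. The function $h=H_g$ is single-valued, and*
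$$h(z)<h(z')\quad\text{whenever}\quad 0<L|z-p|\le|z'-p|<R.\tag{8}$$

*Proof.* **Construction.** Normalise $p=0$ and $R=1/8$. By Lemma 9 we may assume that $\mathcal S_n$ tiles the plane and has finitely many shapes of quads. Take black vertices $p_n'\to1$.

Consider $\langle\chi_c\sigma_{p_n}\mu_{p_n'}\rangle$ in a large wired disc, scaled so that $H(p_n')-H(p_n)=1$. By (B2), $H(p_n)\le H\le H(p'_n)$, so $|X|\le1$. As the disc grows we obtain a non-zero subsequential limit $G_n$, which is bounded. Its function $H$ inherits the principles in (B2), including in exterior domains.

For fixed $n$ we have $G_n\to0$ at infinity. Indeed, by Proposition 7 its blow-downs converge along subsequences to solutions with constant $H$, and these vanish.

Now rescale so that $\max|G_n|=1$ outside $B(0,\frac14)\cup B(1,\frac14)$. By Lemma 6 this maximum is attained near the two circles. Near each branch point the odd primitive $I_{G_n}$ is bounded on the circle of radius $\frac13$, and hence inside it. Proposition 7 gives a limit $g\not\equiv0$ on $\mathbb C\setminus\{0,1\}$. Near infinity $g$ is single-valued and bounded, so it has a limit there. This limit is zero because $h$ is bounded near infinity.

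**Singularities.** By (2), $|g(z)|\le C/|z|$ near $0$, and similarly near $1$. Thus $g^2=\Phi\circ\varphi$, where $\Phi$ is rational and $\varphi$ is a quasiconformal homeomorphism of $\mathbb C$ fixing $0$ and $1$. We claim that the poles of $\Phi$ are at most simple.

Near $0$ write $I_g^2=\Psi\circ\varphi_1$, with $\Psi$ holomorphic and $\varphi_1$ a quasiconformal homeomorphism of $\mathbb C$ fixing $0$. Since $I_g$ is bounded and changes sign around $0$, the order $d$ of $\Psi$ at $0$ is odd and positive. For $z$ on a small circle about $0$, and $w\to0$, we have the two expansions
$$I_g(z+w)-I_g(z)=g(z)w+\overline{g(z)}\,(\vartheta(z+w)-\vartheta(z))+o(|w|),$$
$$I_g(z+w)-I_g(z)=(\sqrt\Psi)'(\varphi_1(z))\,(\varphi_1(z+w)-\varphi_1(z))\,(1+o(1)).$$
By the first, the square of the left side winds as $g^2$ does. In the second, the factor $\varphi_1(z+w)-\varphi_1(z)$ has no zero in the plane, so the square winds $d-2\ge-1$ times. This proves the claim at $0$, and the point $1$ is treated in the same way.

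Since $\Phi$ has at least a double zero at infinity, $g^2=c/(\varphi(\varphi-1))$. So $g$ has no zeros. By quasisymmetry, $|g|$ varies by a factor at most $C(\kappa)$ on each annulus $\rho/2\le|z|\le2\rho$ with $\rho\le1/8$.

**Level lines.** Let $M(\rho)$ and $m(\rho)$ be the maximum and minimum of $h$ on $|z|=\rho$, and put $\ell(\rho)=\rho\max_{|z|=\rho}|g|^2$. By (B2), $h\le M(\rho)$ inside this circle and $h\ge m(\rho)$ outside it. Following the direction $\pm\bar g^2$ for length $\rho/2$ from the extremal points gives
$$M(2\rho)\ge M(\rho)+c\,\ell(\rho),\qquad m(\rho/2)\le m(\rho)-c\,\ell(\rho).$$

Put $\rho_j=2^j\rho$, and suppose $m(\rho_N)\le M(\rho_0)$ with $\rho_N\le1/8$. For $0\le j\le N$,
$$C\ell(\rho_j)\ge M(\rho_j)-m(\rho_j)\ge[M(\rho_j)-M(\rho_0)]+[m(\rho_N)-m(\rho_j)]\ge c\sum_{i\ne j}\ell(\rho_i).$$
Choosing $j$ to minimise $\ell(\rho_j)$ bounds $N$ in terms of $\kappa$. This proves (8). ∎

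**Proof of (3).** Suppose it fails. After rescaling, we have $\mathcal S_n\to\vartheta$ on $B(0,1)$ with $\vartheta(0)=0$, and functions $F_n$ with
$$\operatorname{osc}H_{F_n}\to0,\qquad F_n(0)=e_n\to e,\qquad |e|=1 .$$

*A curve on which $F_n$ is large.* Apply Lemma 5 with $G=e_n$ and $t_0=1$ in $B(0,\frac12)$. By (5), the paths converge to a non-trivial arc $\Gamma$ of the Lipschitz graph $\{H_e=0\}$, where $H_e=\operatorname{Re}(e^2z)+\vartheta$.

*A point where the arguments match.* Take an interior point $z_0$ of $\Gamma$, and a point $p$ with $H_e(p)<0$. Choose $r=|p-z_0|$ so small that $Lr<\frac18$ and $\overline B(p,Lr)\cap\{H_e=0\}\subset\Gamma$. Let $G_n,g,h$ be given by Lemma 10 at $p$.

Let $z_*$ minimise $h$ on $\overline B(p,Lr)\cap\{H_e\ge0\}$. By (8) and Lemma 8, $z_*$ lies on $\Gamma$ and in the open disc. Scale so that $a=g(z_*)$ has modulus one. We claim that $a=\pm e$.

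Suppose not, and normalise $H_a(z_*)=0$. On the segment from $z_*+s\bar e^2$ to $z_*-s\bar a^2$, the difference $H_e-H_a$ equals the positive constant $s(1-\operatorname{Re}(a^2\bar e^2))$. At the first end $H_e\ge(1-\kappa)s$, and at the second $H_a\le-(1-\kappa)s$. By connectedness some point of the segment has both $H_e\ge cs$ and $H_a\le-cs$, with $c>0$ independent of $s$. At that point $h=h(z_*)+H_a+o(s)<h(z_*)$, a contradiction. So on a suitable sheet $g(z_*)=e$.

*Trapping a zero.* There are edges $c_n\to z_*$ and numbers $t_n\ge1$ such that $F_n-t_ne_n$ vanishes on $c_n$. We can therefore choose constants $a_n\to0$ such that $F_n-t_n(G_n+a_n)$ vanishes on $c_n$.

Apply Lemma 5 on the double cover of the annulus $|z_*-p|/L\le|z-p|\le Lr$. On this cover
$$H_{G_n+a_n}=H_{G_n}+2\operatorname{Re}(a_nI_{G_n})+H_{a_n}$$
is single-valued and converges to $h$. By (5), $h$ takes the value $h(z_*)$ somewhere on the boundary of the annulus. This contradicts (8). ∎

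Theorem 4 is proved. We next derive Harnack and boundary estimates. For a disc $B$, write $4B$ for the concentric disc of four times the radius.

**Lemma 11.** *There is $C=C(\kappa)$ such that the following hold whenever $B$ has radius at least $C\delta$ and $\mathcal S$ is $\delta$-space-like on $4B$.*

*(a) If $H=H_F\le0$ on $4B$, then $\min_BH\ge C\max_BH$. The symmetric statement holds for $H\ge0$.*

*(b) Suppose some quads are wired, including all those meeting a continuum that joins $B$ to $\partial(4B)$. Let $X$ solve the propagation equation with these modified weights in $4B$. If $H_X=0$ at the white vertices of all wired quads, then $\max_B|H_X|\le(1-1/C)\max_{4B}|H_X|$.*

*Proof.* We argue by contradiction along a sequence with $C=n$. Rescale so that $B$ is fixed and $\mathcal S_n\to\vartheta$.

*Claim.* If $H_n\le0$ on $4B$, and $H_n(y_n)\ge-s_n$ for some $y_n\in B$ and $s_n>0$, then $H_n\ge-O(s_n)$ on a path from $y_n$ that contains a loop around $B$.

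First consider one step. Suppose $\rho<|y_n-p|\le3\rho$, with $\rho$ small and fixed. By Lemma 10, after scaling $G_n$, the values of $H_{G_n}$ near $|z-p|=3L\rho$ exceed $H_{G_n}(y_n)+2$.

The function $H_n-s_nH_{G_n}$ has no strict local maximum in the annulus $\rho\le|z-p|\le3L\rho$. After adding a small generic constant to $G_n$ on the double cover, none of its increments vanishes. So it increases along some path from $y_n$ to the boundary of the annulus. On this path $H_n\ge-O(s_n)$. The path cannot reach the outer circle, since there we would have $H_n>0$. Hence it reaches the inner circle.

Repeat this step for a fixed finite chain of centres $p$, spaced at most $\rho$ apart. Choose them along a curve in $3B$ that starts at $\lim y_n$, goes around $2B$ and crosses itself. For small $\rho$ this proves the claim.

Part (a) follows from the claim and the minimum principle inside the loop. For $H\ge0$, exchange the colours.

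For (b), let $M_n=\max_{4B}|H_n|$, and suppose first that $H_n(y_n)>(1-1/n)M_n$. Run the construction for $H_n-M_n$ with $s_n=M_n/n$. Along the path $H_n>0$, so it never visits a white vertex or the centre of a wired quad.

The comparison principle remains valid at black vertices. To see this, let $Y$ be a solution for the original angles $\theta$, and let $\theta'\le\theta$ be the modified angles. A strict local maximum of $H_X-H_Y$ at a black vertex would give, on consecutive edges around it,
$$|X_k|>|Y_k|,\qquad X_kX_{k+1}\cos\theta'_k>Y_kY_{k+1}\cos\theta_k .$$
These inequalities are incompatible at an index where $X$ changes sign.

We therefore obtain a loop around $B$ that avoids the white vertices and centres of all wired quads. This contradicts planarity.

If $H_n(y_n)<-(1-1/n)M_n$, use the construction with the colours exchanged. The path keeps $H_n<0$, so it avoids wired quads altogether, since $H_n\ge0$ on them. We reach the same contradiction. ∎

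Combining (a), (3) and Proposition 7 gives a normality criterion, which also applies to spinors away from their branch points.

**(N)** *On a connected open set where $\mathcal S_n\to\vartheta$, suppose $H_{F_n}$ is bounded on one side and bounded at one point. Then a subsequence of $F_n$ converges locally uniformly.*

## 6. Cross-ratios of partition functions

Let $A$ be an open annular domain, $A'\subset A$ a compact sub-annulus, and $\gamma$ a smooth core curve in the interior of $A'$. Suppose $A$ is covered by small quads of an s-embedding.

Complete these quads to a finite weighted quadrangulation of the sphere by adding an *inner part* $\alpha$ and an *outer part* $\beta$. The parts are arbitrary planar ferromagnets, each with a set of marked white vertices. Let $Z(\alpha,\beta)$ be the partition function with the product of the marked spins inserted.

Consider four parts $\alpha,\alpha',\beta,\beta'$ with weights $x<1$, whose numbers of marks have the same parity. Then all four partition functions are positive, and we set
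$$\mathsf R=\frac{Z(\alpha,\beta)\,Z(\alpha',\beta')}{Z(\alpha,\beta')\,Z(\alpha',\beta)} .$$

Let $E_\alpha$ be the space of solutions on $\alpha$ and the annulus together, branching at the marks of $\alpha$. Define the other three spaces similarly. On $A$ their elements are s-holomorphic functions, two-valued in the odd case, with single-valued $H$. Since all marks are white, $H$ satisfies the maximum principle everywhere.

Fix a simple edge cycle $\Gamma$ close to $\gamma$. Let $W_\alpha\subset\mathbb R^\Gamma$ be the space of boundary values of solutions inside $\Gamma$, and $W_\beta$ the corresponding space for the outside. Pair the marks by paths that avoid $A'$, except for one fixed crossing in the odd case.

The matrix in (B3) is invertible, so $\mathbb R^\Gamma=W_\alpha\oplus W_\beta$, and solutions on either side are determined by their values on $\Gamma$. Eliminating the variables off $\Gamma$ gives
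$$Z(\alpha,\beta)^2=c_\alpha c_\beta\,|\det(w_\alpha,w_\beta)|,$$
where $w_\alpha,w_\beta$ are bases of the two spaces, and each constant depends only on its own side.

Write $W_{\alpha'}$ as the graph of $T:W_\alpha\to W_\beta$, and $W_{\beta'}$ as the graph of $T':W_\beta\to W_\alpha$. Then
$$\mathsf R^2=|\det(1-T'T)|.\tag{9}$$

The outer solution $TF$ extends inward over all of $A$, as the difference of the two inner solutions $F+TF$ and $F$. The same holds for $T'$ in the other direction. So in (9) we may regard the operators as maps $T:E_\alpha\to E_\beta$ and $T':E_\beta\to E_\alpha$, with
$$F+TF\in E_{\alpha'},\qquad G+T'G\in E_{\beta'}\quad\text{on }A.$$
We identify these spaces with their images in $L^2(A')$, with norm $\|\cdot\|$. Put
$$\|T\|_*=\sup_{\|F\|\le1}\ \sup_{A'}|TF| .$$
The Hilbert–Schmidt norm of $T$ is at most $(2|A'|)^{1/2}\|T\|_*$. Therefore
$$|\mathsf R^2-1|\le\exp\bigl(2|A'|\,\|T\|_*\|T'\|_*\bigr)-1.\tag{10}$$

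**Proposition 12.** *Suppose the embeddings converge to $\vartheta$ on $A$, while the four parts depend on $n$ arbitrarily. Then $\|T\|_*$ and $\|T'\|_*$ remain bounded.*

*Proof.* A norm-bounded sequence in $E_\alpha$ or $E_{\alpha'}$ is bounded near $\gamma$ by Lemma 6. Its function $H$, normalised at a point of $\gamma$, is then bounded above inside $\gamma$. By (N), the sequence is locally bounded on the part of $A$ inside $\gamma$. The same holds outside $\gamma$ for the outer spaces.

Suppose $\|F_n\|\to0$ while $G_n=TF_n$ satisfies $\sup_{A'}|G_n|=1$. Put $F_n'=F_n+G_n\in E_{\alpha'}$. Then $G_n$ is locally bounded on all of $A$, because inside $\gamma$ it equals $F'_n-F_n$. So $G_n\to g\not\equiv0$.

Near $\gamma$, the function $g$ is the limit of both $F'_n\in E_{\alpha'}$ and $G_n\in E_\beta$. Hence $H_g\le\max_\gamma H_g$ on both sides of $\gamma$, contradicting Lemma 8. The proof for $T'$ is the same. ∎

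**Corollary 13 (mixing).** *There is $C=C(\kappa)$ such that, if the embedding is $\delta$-space-like on $A=\{r<|z|<2r\}$ and $r\ge C\delta$, then*
$$Z(\alpha,\beta)Z(\alpha',\beta')\le C\,Z(\alpha,\beta')Z(\alpha',\beta)$$
*for all parts of equal parity with weights $x\in[0,1]$.*

*Proof.* For weights in $(0,1)$, a sequence of counterexamples would contradict (10) and Proposition 12. The general case follows by continuity. ∎

**Corollary 14 (replacement).** *Let $\mathcal S_n\to\vartheta$ on $U$, and let $K'\subset K\subset U$ be compact. Consider a spin correlation in a bounded domain with wired sets, where the spins and the wired sets stay at positive distance from $K\setminus K'$. Its values on $\mathcal H_n[K]$ and on $\mathcal H_n[K']$ have ratio tending to $1$.*

*Proof.* Add $K\setminus K'$ in finitely many small pieces. By Lemma 9 it suffices to compare two embeddings that converge to $\vartheta$ and coincide outside a disc $B$, where $3B$ contains no marks or wired quads.

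Take $A=3B\setminus\overline{2B}$, and let $\alpha,\alpha'$ be the two unmarked inner parts. Let $\beta,\beta'$ be the common outer part with and without its marks. The ratio of the two correlations is then $\mathsf R$. By (10) it suffices to prove $\|T\|_*\to0$.

Let $\|F_n\|\le1$ and $TF_n\to g$. Both $F_n$ and $F_n+TF_n$ are bounded inside $\gamma$ by Lemma 6, and they converge there to solutions for the *same* $\vartheta$. So $g$ extends to a $\vartheta$-solution inside $\gamma$.

If $g\not\equiv0$, then $H_g\le\max_\gamma H_g$ inside $\gamma$ by Lemma 8, and outside $\gamma$ by (B2). This gives a local maximum on $\gamma$, contradicting Lemma 8. So $g=0$. ∎

## 7. Proof of Theorem 3

Wire the two sets $\{|z|\le r\}$ and $\{|z|\ge R\}$, and let $p_{\mathcal S}(r,R)$ be the correlation of their spins. It is the FK probability that they are connected. By (B4) and Lemma 9, for large $n$,
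$$c(R/r)\le p_{\mathcal R_n}(r,R)\le C(r/R)^\eta .$$
Here $C$, $\eta>0$ and the positive function $c(\cdot)$ depend only on $\kappa$.

Let $\mathcal S_n\to\vartheta$ on $B(0,3R)$, and put $\mathcal H_n=\mathcal H_n[\{0.9r\le|z|\le1.1R\}]$. By monotonicity and Corollary 14,
$$p_{\mathcal S_n}(r,R)=p_{\mathcal H_n}(r,R)\ge p_{\mathcal H_n}(r/2,2R)\sim p_{\mathcal R_n}(r/2,2R).\tag{11}$$
Thus $\liminf p(r,R)\ge c(4R/r)$ for every convergent sequence of embeddings, including the sequences $\mathcal H_n$ themselves.

Now take $r=2$ and $R=N$ large, and write $p=p_{\mathcal H_n}$. Apply Corollary 13, in both parities, to the annuli $\{3<|z|<6\}$ and $\{N/4<|z|<N/2\}$. This gives
$$p(2,N)\,p(1,7)\le C\,p(1,N),\qquad p(1,N)\,p(N/5,2N)\le C\,p(1,2N).$$
The factors $p(1,7)$ and $p(N/5,2N)$ are bounded below independently of $N$. By (11),
$$\limsup_n p_{\mathcal S_n}(2,N)\le C(\kappa)N^{-\eta}.$$

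Fix $N$ so that the right side is less than $\frac14$. By compactness, $p_{\mathcal S}(2,N)\le\frac14$ for every embedding that is $\delta$-space-like on $B(0,3N)$ with $\delta$ small enough. Wiring the two boundaries together at most doubles the crossing probability. So, under any boundary conditions, an open crossing of such an annulus has probability at most $\frac12$.

In the setting of Theorem 3, cover the circle $|z|=3r/2$ by a bounded number of discs of radius $r/(10N)$. By FKG, with probability at least $c(\kappa)$ none of them is connected to the circle of radius $r/20$ with the same centre. On that event there is no open crossing of $\{r<|z|<2r\}$, so there is a dual circuit. Exchanging the colours gives open circuits. ∎

## 8. Stability near a spin and near the boundary

**Lemma 15.** *Suppose the embedding is $\delta$-space-like on $\{r<|z|<R\}$, with $r\ge C\delta$ and $R\ge Cr$. For all inner and outer parts of equal parity with weights $x<1$, we have $|\mathsf R-1|\le C(r/R)^\eta$. Here $C$ and $\eta>0$ depend only on $\kappa$.*

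*Proof.* Fix $\alpha,\alpha'$. For $\rho\ge3r$, consider all outer parts $\beta$ completing the quads that meet $B(0,\rho)$, with weights in $[0,1]$ and $Z(\alpha',\beta)>0$. Let $m_\rho$ and $M_\rho$ be the infimum and supremum of $Z(\alpha,\beta)/Z(\alpha',\beta)$. By Corollary 13, $M_{3r}\le Cm_{3r}$. It suffices to prove
$$M_{8\rho}-m_{8\rho}\le(1-c)(M_\rho-m_\rho).\tag{12}$$

Let $\beta$ be an outer part beyond radius $8\rho$. Expand in the FK configuration $\omega$ on the quads not meeting $B(0,\rho)$. Each $\omega$ is itself an outer part, with weights $0$ and $1$, and
$$\frac{Z(\alpha,\beta)}{Z(\alpha',\beta)}=\mathbb E_\beta\Bigl[\frac{Z(\alpha,\omega)}{Z(\alpha',\omega)}\Bigr].$$
Here $\mathbb P_\beta$ is the FK measure for $(\alpha',\beta)$, conditioned on every cluster containing an even number of marks. The integrand lies in $[m_\rho,M_\rho]$.

Let $\xi$ be the restriction of $\omega$ to $\{\rho<|z|<2\rho\}$. The conditioning event is increasing, so by FKG and Theorem 3, $\xi$ contains an open circuit with probability at least $c$. In that case both partition functions factorise along the circuit, and the integrand depends only on $\xi$.

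Apply Corollary 13 on $\{3\rho<|z|<6\rho\}$, with inner parts given by $\alpha'$ with and without $\xi$ imposed. It shows that the laws of $\xi$ under any two measures $\mathbb P_\beta$ are comparable within a factor $C$. So all the expectations above share a common contribution of mass at least $c/C$. This proves (12). ∎

**Lemma 16.** *Let $\mathcal S_n\to\vartheta$ near the closure of a Jordan domain $\Omega$. Let $\Omega_n$ be Jordan domains that eventually contain each compact subset of $\Omega$ and lie in each neighbourhood of $\overline\Omega$. If the sets of white vertices $S_n$ stay in a compact subset of $\Omega$, then $\langle\sigma_{S_n}\rangle^+_{\Omega_n}\sim\langle\sigma_{S_n}\rangle^+_{\Omega}$, where $\sigma_S=\prod_{u\in S}\sigma_u$.*

*Proof.* Take an annulus $A\Subset\Omega$ surrounding the compact set. Let $\beta,\beta'$ be the outer parts for $\Omega$ and $\Omega_n$, each with one mark on its wired set.

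We choose a convenient inner part $\alpha$. Fix a point $p$ in the hole of $A$. Compose $\vartheta$ with a map that collapses a tiny disc to $p$, is the identity outside a small disc, and has Lipschitz constant close to one. The new function has Lipschitz constant less than one and is constant near $p$. Use Lemma 9 to realise it by changing the embedding only inside the hole, and mark one white vertex tending to $p$. Limits of solutions on $\alpha$ are then holomorphic spinors near $p$.

**Step 1: boundary values.** Let $G_n\in E_\beta$ be bounded in norm, with $H$ normalised to vanish on the wired set. By (N), $G_n\to g$ between $\gamma$ and $\partial\Omega$. We claim that $H_{G_n}$ is bounded there, and that its limit tends to zero at $\partial\Omega$.

If $H_{G_n}$ is bounded, the second assertion follows by iterating Lemma 11(b) at boundary points. By (B2), the maximum of $|H_{G_n}|$ outside $\gamma$ is attained near $\gamma$. If it were unbounded, dividing by it would give a limit equal to the constant $\pm1$. This again contradicts Lemma 11(b).

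The same holds for $\beta'$. By polarisation, if $g_1,g_2$ are limits for the same outer part, then $H[g_1,g_2]$ is single-valued and can be normalised to vanish at $\partial\Omega$.

**Step 2: a common solution.** On $(\alpha,\beta)$ consider $\langle\chi_c\,\sigma_{\rm wired}\,\mu_{v_n}\rangle$, with black vertices $v_n\to p$. It restricts to a non-zero element of $E_\beta$, which we scale to have norm one. By (B2) its function $H$ is non-negative. By (N) it converges on $\Omega\setminus\{p\}$ to some $\psi\not\equiv0$.

The function $H_\psi$ is non-negative and harmonic in a punctured neighbourhood of $p$. Therefore
$$\psi(z)=ia\,(z-p)^{-1/2}+O(|z-p|^{1/2}),\qquad a\in\mathbb R .$$
We have $a\ne0$. Otherwise $H_\psi$ would be harmonic at $p$, and would vanish identically by Step 1 and Lemma 8.

Let $\psi'$ be the analogous limit for $\beta'$, rescaled to have the same $a$. Then $H_\psi-H_{\psi'}=H[\psi+\psi',\psi-\psi']$ is harmonic at $p$ and vanishes at $\partial\Omega$. By Lemma 8, $\psi=\psi'$.

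**Step 3: $\|T'\|_*\to0$.** Let $G_n\in E_\beta$ with $\|G_n\|\le1$. Put $F_n=T'G_n\in E_\alpha$ and $G'_n=G_n+F_n\in E_{\beta'}$. By Proposition 12 and (N) these have limits $g$, $f$ and $g'$. The formula $f=g'-g$ extends $f$ to $\Omega\setminus\{p\}$.

The function $H_f$ is single-valued and bounded above near $p$, so
$$f(z)=b\,(z-p)^{-1/2}+O(|z-p|^{1/2}),\qquad b\in\mathbb R .$$
By Steps 1 and 2, $H[\psi,f]=H[\psi',g']-H[\psi,g]$ is single-valued and vanishes at $\partial\Omega$. Its period around $p$ is $-2\pi ab$, so $b=0$. It is therefore harmonic at $p$, and Lemma 8 gives $f=0$.

Now apply (10), taking for $\alpha'$ the original inner part with any odd set of marks. We obtain numbers $\lambda_n$ such that
$$\langle\sigma_{S_n}\rangle^+_{\Omega_n}\sim\lambda_n\langle\sigma_{S_n}\rangle^+_\Omega\qquad\text{for all odd }S_n .\tag{13}$$
Since $A$ may surround any compact subset of $\Omega$, the same $\lambda_n$ serves for all compact subsets.

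**Step 4: removing $\lambda_n$.** Fix $\epsilon>0$. We show that for a vertex $w$ at a sufficiently small fixed distance from $\partial\Omega$, in both domains and for large $n$,
$$\langle\sigma_{S_n}\rangle\langle\sigma_w\rangle\le\langle\sigma_{S_n}\sigma_w\rangle\le(1-\epsilon)^{-2}\langle\sigma_{S_n}\rangle\langle\sigma_w\rangle.\tag{14}$$

Take $z_0\in\partial\Omega$ and radii $s_1\ll s_2\ll s_3$, with $w\in B(z_0,s_1)$ and $S_n$ outside $B(z_0,s_3)$. Let $\langle\cdot\rangle^*$ be the measure with the circle $|z-z_0|=s_2$ also wired. The Griffiths inequalities give the lower bound in (14), and also $\langle\sigma_{S_n}\sigma_w\rangle\le\langle\sigma_{S_n}\rangle^*\langle\sigma_w\rangle^*$.

By Theorem 3, each of the two annuli between the three radii contains an open circuit with probability at least $1-\epsilon$. Such a circuit meets the wired exterior. Conditioning on the innermost circuit of the outer annulus gives $\langle\sigma_{S_n}\rangle\ge(1-\epsilon)\langle\sigma_{S_n}\rangle^*$. The outermost circuit of the inner annulus gives the same bound for $w$. This proves (14).

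For even $S_n$, apply (13) to $S_n\cup\{w\}$ and to $\{w\}$. With (14), and $\epsilon\to0$, this proves the lemma for even sets. Applying that case and (14) to a pair $\{u,w\}$ gives $\lambda_n^2\to1$. The odd case follows from (13). ∎

## 9. Convergence of spin correlations

**Proof of Theorem 1.** On $\mathcal R_n$, write $\sigma_{z_j}$ for the spin at a site closest to $z_j$. Fix a small $r$ and put
$$\lambda_j=\frac{\langle\sigma_{u_j}\rangle^+_{B(z_j,2r),\,\mathcal H_n[\overline B(z_j,r)]}}{\langle\sigma_{z_j}\rangle^+_{B(z_j,2r),\,\mathcal R_n}} .$$

Let $\Omega'\Subset U$ be a Jordan domain containing a compact neighbourhood $K$ of $\overline\Omega$. We first show that
$$\langle\sigma_{u_1}\cdots\sigma_{u_k}\rangle^+_{\Omega',\mathcal H_n[K]}\sim\lambda_1\cdots\lambda_k\,\langle\sigma_{z_1}\cdots\sigma_{z_k}\rangle^+_{\Omega',\mathcal R_n}.\tag{15}$$

Fix $s\ll r$. By Corollary 14 we may replace $K$ by $\bigcup_j\overline B(z_j,s)$. For the same reason we may replace $\overline B(z_j,r)$ by $\overline B(z_j,s)$ in the definition of $\lambda_j$.

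Now remove the small discs one at a time. Apply Lemma 15, in both parities, to the annulus $\{2s<|z-z_j|<r\}$. The two inner parts are those before and after the removal. The two outer parts are the actual one and the one wired outside $B(z_j,2r)$. It follows that removing the $j$-th disc divides the correlation by $\lambda_j(1+O((s/r)^\eta)+o(1))$. Letting $n\to\infty$ and then $s\to0$ proves (15).

Let $K$ and $\Omega'$ shrink to $\overline\Omega$ so slowly with $n$ that (15) still holds. Apply Lemma 16 to the sequences $\mathcal H_n[K]$ and $\mathcal R_n$. Since $\mathcal H_n[K]$ agrees with $\mathcal S_n$ near $\overline\Omega$, we obtain
$$\langle\sigma_{u_1}\cdots\sigma_{u_k}\rangle^+_{\Omega,\mathcal S_n}\sim\lambda_1\cdots\lambda_k\,\langle\sigma_{z_1}\cdots\sigma_{z_k}\rangle^+_{\Omega,\mathcal R_n}.$$
The same statement for one spin in $\Omega_j$ has the same factor $\lambda_j$. So the ratio in (1) is asymptotic to the corresponding ratio on $\mathcal R_n$.

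That ratio is bounded away from $0$ and $\infty$. Indeed, its numerator and denominator are both comparable to $\prod_j\langle\sigma_{z_j}\rangle^+_{B(z_j,r)}$. The upper bounds follow by wiring the circles of radius $r$. The lower bounds follow from RSW and FKG, by surrounding each $z_j$ with an open circuit inside $B(z_j,r)$ that is joined to the boundary.

Any two sequences converging to $\vartheta$ admit a common choice of $\varepsilon_n$, and hence the same lattices $\mathcal R_n$. Their ratios (1) are therefore asymptotically equal. Applying this to two subsequences that realise the upper and lower limits proves convergence. It also proves that the limit does not depend on the sequence.

In the full-plane case, Theorem 3 holds at all large scales. Conditioning on the outermost open circuit around the spins shows that, for even $k$, any infinite-volume correlation lies between $1-CR^{-\eta}$ and $1$ times the plus correlation in $B(0,R)$, uniformly in large $n$. Let $n\to\infty$ and then $R\to\infty$. ∎

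**Proof of Corollary 2.** By Theorem 1 it suffices to compute the limit for one sequence converging to $\vartheta$ on $U$. We obtain one by re-embedding the critical square lattice, as in [CIM, §3.3] and [M1].

The Weierstrass representation gives holomorphic functions $f,g$ on $\zeta(U)$, with $\operatorname{Im}(\bar fg)\ne0$, such that
$$\tfrac12(\vartheta+\operatorname{Re}z)=\operatorname{Re}\!\int\! f^2d\zeta,\qquad\tfrac12(\vartheta-\operatorname{Re}z)=\operatorname{Re}\!\int\! g^2d\zeta,\qquad\tfrac12\operatorname{Im}z=\operatorname{Re}\!\int\! fg\,d\zeta .$$
By Runge's theorem, $f$ and $g$ are locally uniform limits of s-holomorphic polynomials on square lattices of vanishing mesh in the $\zeta$-plane. Let $X,Y$ be the corresponding real solutions.

Redraw the lattice with edge vectors $(X+iY)^2$, so that $Q=H_X+H_Y$. The Ising weights are unchanged [C, §2]. By Proposition 7, the new positions and heights converge to $(z,\vartheta)$.

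Near each vertex the new picture is a small perturbation of a scaled Lorentz transform of the square lattice, so it is locally a tiling. It converges to a homeomorphism, so by a degree argument it is a tiling on compact sets.

For this sequence, (1) is a ratio of critical square-lattice correlations in domains approximating $\zeta(\Omega)$ and $\zeta(\Omega_j)$. By [CHI], the $k$-point plus correlation at mesh $\delta$, divided by $\delta^{k/8}$, converges to the $k$-th power of a lattice constant times a conformally covariant function of weight $1/8$. In the upper half-plane this function is
$$\prod_j(2\operatorname{Im}w_j)^{-1/8}\Bigl(2^{-k/2}\sum_{s\in\{\pm1\}^k}\prod_{i<j}\Bigl|\frac{w_i-w_j}{w_i-\overline{w_j}}\Bigr|^{s_is_j/2}\Bigr)^{1/2}.$$
The powers of $\delta$ and the lattice constants cancel in (1), which proves the corollary. ∎
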